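\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{thm}

\def\Rad{\operatorname{Rad}\nolimits}
\def\Soc{\operatorname{Soc}\nolimits}
\def\Spec{\operatorname{Spec}\nolimits}
\def\Ker{\operatorname{Ker}\nolimits}
\def\Coker{\operatorname{Coker}\nolimits}
\def\Grass{\operatorname{Grass}\nolimits}
\def\SL{\operatorname{SL}\nolimits}
\def\HHH{\operatorname{H}\nolimits}
\def\ch{\operatorname{ch}\nolimits}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\CV}{\mathbb V}
\newcommand{\CW}{\mathbb W}
\newcommand{\cE}{\mathcal E}
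\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}


\begin{document}

\title[Modules of constant rank and bundles on $\bP^5$]{Modules of constant rank and new rank two bundles on $\bP^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate an algebraic vector bundle on $\bP^5$ to a graded module of constant rank for three commuting nilpotent operators. In characteristic two we find a sequence of such modules whose bundles are stable of rank two. These bundles fall into infinitely many classes under pull-back by finite maps. In particular, the indecomposable rank two bundles on $\bP^5$ do not all come from the bundle found by Tango in 1976, nor from any finite list of bundles. We also prove that all the maximal radical ranks and minimal socle ranks of a module for an elementary abelian $p$-group are independent of the choice of generators of the group algebra. This was left open by Carlson, Friedlander and Pevtsova.
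\end{abstract}

\maketitle

\tableofcontents

Modules of constant Jordan type were introduced by Carlson, Friedlander and Pevtsova in \cite{CFP08}, and Friedlander and Pevtsova showed in \cite{FP11} that they give rise to algebraic vector bundles. For an elementary abelian $p$-group these bundles live on a projective space. Benson and Pevtsova \cite{BP} proved that every bundle occurs, up to a Frobenius twist, and in \cite{CFP12} the construction was carried over to Grassmannians. One attraction of this circle of ideas, developed at length in \cite{Ben}, is the hope that modules might supply vector bundles which are hard to find by geometry.

The hardest to find are the indecomposable bundles of rank two. Hartshorne \cite{Har} conjectured that there are none on $\bP^d$ for $d\geq 7$. On $\bP^4$ one has the Horrocks--Mumford bundle \cite{HM} and, in positive characteristic, the bundles of Mohan Kumar \cite{Kum}. On $\bP^5$, Tango \cite{Tan} found an example in characteristic two. Other constructions in that characteristic were given by Horrocks \cite{Hor} and by Mohan Kumar, Peterson and Rao \cite{KPR}, and Faenzi \cite{Fae} identified Tango's bundle as a pull-back of the Cayley bundle on the five dimensional quadric. Any one bundle produces infinitely many others by twisting and by pulling back along finite maps, including the weighted maps used in \cite{Hor}. To our knowledge, all the indecomposable rank two bundles on $\bP^5$ in the literature arise from the Cayley bundle in this way.

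In this paper we use modules of constant rank to construct bundles which do not. They are easy to write down. Assume that the characteristic is two, let $q=2^n$ with $n\geq 1$, and let $\theta_i$ be the minor obtained by omitting the $i^{th}$ column of the matrix
\[
\begin{pmatrix} y_0^q & y_1^q & y_2^{q-1}\\ y_3^q & y_4^q & y_5^{q-1}\end{pmatrix}.
\]
Up to a twist, our bundle $\cE_n$ is the sheaf of syzygies of the three forms
\[
\theta_1^{q^2},\qquad \theta_2^{q^2},\qquad \theta_3^{2q-1}+\theta_1^q\theta_2^q .
\]
We prove the following.
\begin{enumerate}
\item The sheaf $\cE_n$ is a stable vector bundle of rank two on $\bP^5$, with $c_1=0$ and $c_2=q^2(q-1)^2(2q-1)$ (Theorem \ref{th:main}).
\item Its graded module of sections requires at least $2^{n+1}$ generators (Theorem \ref{th:gens}).
\item Infinitely many of the $\cE_n$ have the property that no two of them admit a common pull-back. Only finitely many $\cE_n$ have a pull-back in common with Tango's bundle, or with any other given bundle (Corollary \ref{cor:new}).
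\end{enumerate}
Characteristic two is used in an essential way. We make no claim about rank two bundles in other characteristics or on larger projective spaces.

The link with representation theory is the following. Let $N$ be a finite dimensional module for three commuting nilpotent operators. The construction of \cite{FP11} attaches to $N$ sheaves on the projective plane of linear combinations of the operators. We instead extend scalars, sending the three operators to the three minors of a generic $2\times 3$ matrix. Away from the zero matrix these minors satisfy a single linear relation, which varies from point to point. As a result, the second syzygy of the extended module is locally free there exactly when $N$ has constant rank. Its rank is the number of relations of $N$ minus the number of generators. Hence a complete intersection of constant rank gives a bundle of rank two, however large its dimension may be.

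Section \ref{se:radsoc} concerns the rank conditions themselves. Friedlander, Pevtsova and Suslin \cite{FPS} proved that the maximal Jordan type of a module does not depend on the generators chosen for the group algebra. For restrictions to shifted subgroups of rank $r>1$, the corresponding statement was obtained in \cite[\S 2]{CFP12} for the first radical and socle, and was left open for the higher ones. Theorem \ref{th:indep} proves it for all of them. The later sections do not depend on this theorem.

In Section \ref{se:modules} we exhibit the complete intersections of constant rank. Section \ref{se:construction} contains the general construction of bundles, which is valid in every characteristic. In Section \ref{se:ranktwo} we compute the Chern classes of $\cE_n$ and prove stability, and in Section \ref{se:pullback} we compare the $\cE_n$ with pull-backs of other bundles.

Throughout, $k$ is an algebraically closed field. It has characteristic two in Sections \ref{se:modules}, \ref{se:ranktwo} and \ref{se:pullback}. For standard facts on depth and free resolutions we refer to \cite{BH}.

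\section{Radicals, socles and constant rank}
\label{se:radsoc}

Let $\Lambda$ be a finite dimensional commutative local $k$-algebra, for example the group algebra of an abelian $p$-group in characteristic $p$. Let $\CV\subset\Rad(\Lambda)$ be a vector space complement to $\Rad^2(\Lambda)$, and let $M$ be a finite dimensional $\Lambda$-module. Following \cite{CFP12}, for an $r$-plane $U\in\Grass(r,\CV)$ and $j\geq 1$ we set
\[
\Rad^j_U(M)=U^jM,\qquad \Soc^j_U(M)=\{v\in M \mid U^jv=0\}.
\]
If $\CW$ is a second complement, there is a unique linear isomorphism $\psi:\CV\to\CW$ with $\psi(x)\equiv x$ modulo $\Rad^2(\Lambda)$.

\begin{thm}
\label{th:indep}
Let $1\leq r\leq\dim\CV$ and $j\geq 1$. The two functions
\[
U\mapsto\dim\Rad^j_U(M),\qquad U\mapsto\dim\Rad^j_{\psi(U)}(M)
\]
on $\Grass(r,\CV)$ have the same maximum and attain it at the same points. The two functions defined in the same way by $\Soc^j$ have the same minimum and attain it at the same points.
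\end{thm}

\begin{proof}
Choose a basis $x_1,\ldots,x_d$ of $\CV$, and write $\psi(x_l)=x_l+\sum_s g_{ls}x_s$ with $g_{ls}\in\Rad(\Lambda)$. Let $P=k[Y_{il}]$, where $1\leq i\leq r$ and $1\leq l\leq d$. In $P\otimes\Lambda$ put
\[
\Theta_i=\sum_l Y_{il}x_l,\qquad \Theta'_i=\sum_l Y_{il}\psi(x_l).
\]
The formula $\sigma(Y_{is})=Y_{is}+\sum_l Y_{il}g_{ls}$ defines an automorphism $\sigma$ of the $\Lambda$-algebra $P\otimes\Lambda$, and $\sigma(\Theta_i)=\Theta'_i$. Since $\sigma$ is the identity modulo a nilpotent ideal, it fixes every prime ideal. Since it is $\Lambda$-linear, it induces a $\sigma$-semilinear automorphism of $P\otimes M=(P\otimes\Lambda)\otimes_\Lambda M$.

Let $e$ be the number of monomials of degree $j$ in $r$ variables. Evaluating them at the $\Theta_i$ gives maps
\[
(P\otimes M)^{\oplus e}\to P\otimes M\qquad\text{and}\qquad P\otimes M\to (P\otimes M)^{\oplus e}.
\]
Let $Q$ be the cokernel of either one, and let $Q'$ be the corresponding cokernel formed with the $\Theta'_i$. Then $\sigma$ induces a semilinear isomorphism $Q\to Q'$. Consequently, $Q$ and $Q'$ have the same depth at each prime of $P\otimes\Lambda$, and the same length at its unique minimal prime.

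That length is the rank over $P$. Since $P\otimes\Lambda$ is finite over $P$, the depth at a closed point $y$ may be computed over the regular local ring $P_y$. By the Auslander--Buchsbaum formula, $Q_y$ is therefore free over $P_y$ if and only if $Q'_y$ is. For a finitely generated $P$-module, the minimal dimension of a fiber is the rank, and it is attained exactly where the module is free. So the fiber dimensions of $Q$ and $Q'$ have the same minimum and attain it at the same points.

The closed points $y$ at which the matrix $(Y_{il})$ has rank $r$ form a dense open set, and they are the ordered bases of the planes $U\in\Grass(r,\CV)$. At such a point the fiber of $Q$ has dimension $\dim M-\dim\Rad^j_U(M)$ for the first map, and $(e-1)\dim M+\dim\Soc^j_U(M)$ for the second. The same holds for $Q'$ with $\psi(U)$ in place of $U$.
\end{proof}

In particular, the properties of constant $r$-radical type and constant $r$-socle type defined in \cite{CFP12} do not depend on $\CV$. For the rest of the paper we need only the case $r=j=1$, with three generators. We set
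\[
A=k[x_1,x_2,x_3].
\]

\begin{defn}
Let $N$ be a finite dimensional $A$-module on which the $x_i$ act nilpotently. We say that $N$ has \emph{constant rank} if $\dim N/\ell N$ is the same for all non-zero linear forms $\ell\in A$.
\end{defn}

In characteristic $p$, such a module is a representation of $(\bZ/p^e)^3$ for large $e$. Every module of constant Jordan type for $(\bZ/p)^3$ is an example.

\section{Complete intersections of constant rank}
\label{se:modules}

In this section $k$ has characteristic two. We fix $n\geq 1$ and write
\[
q=2^n,\qquad m=2q-1.
\]

\begin{defn}
\label{de:N}
Let $N_n=A/(f_1,f_2,f_3)$, where
\[
f_1=x_1^{q^2},\qquad f_2=x_2^{q^2},\qquad f_3=x_3^{m}+x_1^qx_2^q .
\]
\end{defn}

The $x_i$ are nilpotent on $N_n$, so $f_1,f_2,f_3$ is a regular sequence. The next lemma treats a general linear form. It rests on an Artin--Schreier equation, and it is here that the characteristic matters.

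\begin{lemma}
\label{le:key}
Let $w=c_1x_1+c_2x_2$ with $c_1,c_2\in k^\times$, and let
\[
B=k[[x_1,x_2]]/(w^m+x_1^qx_2^q).
\]
Then $x_1^{q^2}$ and $x_2^{q^2}$ generate the same ideal of $B$.
\end{lemma}

\begin{proof}
Since $w$ does not divide $x_1^qx_2^q$, it is not a zero divisor in $B$, and we may calculate in $B[1/w]$. Put
\[
\xi=(c_1x_1/w)^q,\qquad \eta=(c_2x_2/w)^q,\qquad \gamma=(c_1c_2)^q .
\]
Then $\xi+\eta=1$ and $\xi\eta=\gamma/w$, so that $\xi^2+\xi=\gamma/w$. Adding the $2^i$-th powers of this equation for $0\leq i<n$, we get
\[
\xi^q+\xi=\sum_{i=0}^{n-1}(\gamma/w)^{2^i}.
\]
It follows that
\[
u=w^q\xi^q=(c_1x_1)^q+\sum_{i=0}^{n-1}\gamma^{2^i}w^{q-2^i}
\]
lies in the maximal ideal of $B$. So does $v=w^q\eta^q=u+w^q$. Moreover,
\[
uv=w^{2q}(\gamma/w)^q=\gamma^qw^q=\gamma^q(u+v).
\]
Hence $u=(1+\gamma^{-q}u)\,v$, and $u$ and $v$ differ by a unit of $B$. The lemma follows because
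\[
(c_1x_1)^{q^2}=w^{q^2-q}\,u,\qquad (c_2x_2)^{q^2}=w^{q^2-q}\,v. \qedhere
\]
\end{proof}

\begin{thm}
\label{th:const}
The module $N_n$ has constant rank. More precisely, $\dim N_n/\ell N_n=q^2m$ for every non-zero linear form $\ell$.
\end{thm}

\begin{proof}
We distinguish three cases, and use the symmetry between $x_1$ and $x_2$.

\vspace{0.05in}
I. Suppose that $\ell$ does not involve $x_3$, say $\ell=x_2+cx_1$. Then
\[
N_n/\ell N_n=k[x_1,x_3]/(x_1^{q^2},\ x_3^m+c^qx_1^{2q}),
\]
which is free of rank $m$ over $k[x_1]/(x_1^{q^2})$.

\vspace{0.05in}
II. Suppose that $\ell=x_3+cx_2$, where $c$ may be zero. Modulo $\ell$ we have $f_3=x_2^qg$ with $g=x_1^q+c^mx_2^{q-1}$. Multiplication by $x_2^q$ gives an exact sequence
\[
0\to \frac{k[x_1,x_2]}{(x_1^{q^2},\,x_2^{q^2-q},\,g)}\to N_n/\ell N_n\to \frac{k[x_1,x_2]}{(x_1^{q^2},\,x_2^q)}\to 0 .
\]
Since $g^q=x_1^{q^2}+c^{mq}x_2^{q^2-q}$, the relation $x_1^{q^2}$ is redundant in the first term. As $g$ is monic of degree $q$ in $x_1$, that term has dimension $q(q^2-q)$. The last term has dimension $q^3$, and the sum is $q^2m$.

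\vspace{0.05in}
III. Suppose that $\ell=x_3+c_1x_1+c_2x_2$ with $c_1c_2\neq 0$. By Lemma \ref{le:key},
\[
N_n/\ell N_n=B/(x_1^{q^2},x_2^{q^2})=B/(x_1^{q^2}).
\]
The element $x_1$ is not a zero divisor in $B$, and $B/(x_1)=k[[x_2]]/(x_2^m)$. So the dimension is again $q^2m$.
\end{proof}

\section{Construction of bundles on $\bP^5$}
\label{se:construction}

In this section the characteristic of $k$ is arbitrary. Let $S=k[a_1,a_2,a_3,b_1,b_2,b_3]$ be the coordinate ring of the space $\bA^6$ of $2\times 3$ matrices. The minors
\[
\theta_1=a_2b_3-a_3b_2,\qquad \theta_2=a_3b_1-a_1b_3,\qquad \theta_3=a_1b_2-a_2b_1
\]
generate a prime ideal $\fp$ of height two, and they satisfy $\sum a_i\theta_i=\sum b_i\theta_i=0$. We regard $S$ as an $A$-algebra by means of $x_i\mapsto\theta_i$.

\begin{thm}
\label{th:bundle}
Let $N$ be a finite dimensional $A$-module on which the $x_i$ act nilpotently. Choose a presentation
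\[
A^{\oplus\beta}\xrightarrow{\ \Phi\ }A^{\oplus\alpha}\to N\to 0,
\]
and let $K=\Ker\{\Phi\otimes_A S: S^{\oplus\beta}\to S^{\oplus\alpha}\}$. Then $K$ is locally free on $\bA^6\setminus\{0\}$ if and only if $N$ has constant rank. In that case $K$ has rank $\beta-\alpha$, and the length of $N\otimes_AS_\fp$ is the common value of $\dim N/\ell N$.
\end{thm}

\begin{proof}
We work on the open set $b_3\neq 0$. The other five coordinates are treated in the same way. Let $R=k[a_3,b_1,b_2,b_3^{\pm1}]$. The formulas for $\theta_1$ and $\theta_2$ can be solved for $a_2$ and $a_1$, so that $S'=S[1/b_3]$ is the polynomial ring $R[\theta_1,\theta_2]$. In this ring $\theta_3=-(b_1\theta_1+b_2\theta_2)/b_3$. Thus, as an $A$-algebra,
\[
S'=(R\otimes A)/(\Theta),\qquad \Theta=b_1x_1+b_2x_2+b_3x_3 .
\]
Therefore
\begin{equation}
\label{eq:coker}
C=N\otimes_AS'=\Coker\{\Theta:R\otimes N\to R\otimes N\}.
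\end{equation}
This is a finitely generated $R$-module. Its fibers at closed points are the spaces $N/\ell N$, where $\ell$ runs through the linear forms involving $x_3$.

Suppose that $N$ has constant rank. Since $R$ is a finitely generated domain over $k$, the module $C$ is projective over $R$, of rank $\dim N/\ell N$. The Koszul complex of the two operators $\theta_i\otimes 1-1\otimes\theta_i$, $i=1,2$, on $S'\otimes_RC$ is then a projective resolution of length two of the $S'$-module $C$. The exact sequence
\begin{equation}
\label{eq:syz}
0\to K[1/b_3]\to (S')^{\oplus\beta}\to (S')^{\oplus\alpha}\to C\to 0
\end{equation}
shows that $K[1/b_3]$ is projective. Its rank is $\beta-\alpha$ because $C$ is a torsion module. Finally $S'/\fp S'=R$, so the length of $C_\fp$ is the rank of $C$ over $R$.

Conversely, suppose that $K[1/b_3]$ is projective. By \eqref{eq:syz} and the Auslander--Buchsbaum formula, $C$ has depth at least $4$ at every closed point of its support. Since $C$ is finite over the four dimensional regular ring $R$, it is projective over $R$. Hence $\dim N/\ell N$ is constant among the forms involving $x_3$. The same holds for $x_1$ and $x_2$, and these three sets of forms have a common member.
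\end{proof}

\begin{remark}
The map $\Theta$ of \eqref{eq:coker} is the universal operator of Friedlander and Pevtsova \cite{FP11}. Its cokernel has rank $\dim N/\ell N$, which is large in our examples. The rank of $K$ depends only on the size of a presentation of $N$.
\end{remark}

To pass to projective space we use the weighted pull-back of Horrocks \cite{Hor}. Choose positive integers $t_1,t_2,t_3$, and grade $S$ and $A$ by
\[
\deg a_i=\deg b_i=t_i,\qquad \deg x_i=t_1+t_2+t_3-t_i .
\]
Let $T=k[y_0,\ldots,y_5]$ be the homogeneous coordinate ring of $\bP^5$ with its usual grading. We make $T$ a graded $S$-algebra by
\[
a_i\mapsto y_{i-1}^{t_i},\qquad b_i\mapsto y_{i+2}^{t_i}.
\]
For a sheaf $\cF$ on $\bP^5$ we write $\Gamma_*(\cF)=\bigoplus_d\HHH^0(\bP^5,\cF(d))$.

\begin{cor}
\label{cor:proj}
Suppose that $N$ is graded and has constant rank, and that $\Phi$ is a map of graded free modules. Then the sheaf $\cK$ associated to $K\otimes_ST$ is a vector bundle of rank $\beta-\alpha$ on $\bP^5$, and $\Gamma_*(\cK)=K\otimes_ST$.
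\end{cor}

\begin{proof}
The map $\Spec T\to\Spec S$ sends only the origin to the origin, so the first assertion follows from Theorem \ref{th:bundle}. Since $T$ is free over $S$, the module $K\otimes_ST$ is the kernel of the map $\Phi\otimes_AT$ of free modules. The second assertion now follows from the left exactness of $\Gamma_*$.
\end{proof}

\begin{ex}
Let $N=k$, presented by $(x_1,x_2,x_3)$. By the Hilbert--Burch theorem, $K$ is free on the two rows $(a_1,a_2,a_3)$ and $(b_1,b_2,b_3)$. So the trivial module gives a split bundle of rank two.
\end{ex}

\section{Bundles of rank two}
\label{se:ranktwo}

We return to characteristic two and to the notation of Section \ref{se:modules}. We take
\[
(t_1,t_2,t_3)=(q,\,q,\,q-1).
\]
Then $x_1$ and $x_2$ have degree $m$, and $x_3$ has degree $2q$. The polynomials $f_1,f_2,f_3$ of Definition \ref{de:N} are homogeneous, of degrees
\[
d_1=d_2=q^2m,\qquad d_3=2qm.
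\]
We denote their images in $S$ by the same letters, and we set
\[
\nu=\tfrac12(d_1+d_2+d_3)=q(q+1)m.
\]

\begin{defn}
Let
\[
K_n=\Ker\{(f_1,f_2,f_3):S(-d_1)\oplus S(-d_2)\oplus S(-d_3)\to S\}.
\]
Let $\cK_n$ be the sheaf on $\bP^5$ associated to $K_n\otimes_ST$, and let $\cE_n=\cK_n(\nu)$.
\end{defn}

\begin{thm}
\label{th:main}
For every $n\geq 1$, the sheaf $\cE_n$ is a stable vector bundle of rank two on $\bP^5$, defined over $\bF_2$. In particular, it is indecomposable. Its Chern classes are
\[
c_1(\cE_n)=0,\qquad c_2(\cE_n)=q^2(q-1)^2(2q-1).
\]
\end{thm}

\begin{proof}
By Theorem \ref{th:const} and Corollary \ref{cor:proj}, $\cE_n$ is a vector bundle of rank two. It is visibly defined over $\bF_2$. There is an exact sequence
\begin{equation}
\label{eq:four}
0\to\cK_n\to\bigoplus_{i=1}^3\cO(-d_i)\to\cO\to\cO_Y\to 0,
\end{equation}
where $Y$ is defined by the $f_i$ and has codimension two. Hence $c_1(\cK_n)=-2\nu$ and $c_1(\cE_n)=0$.

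Let $Z\subset\bP^5$ be defined by $\fp T$, and put $\tau=t_1+t_2+t_3$. The Hilbert--Burch resolution
\[
0\to\cO(-\tau)^{\oplus 2}\to\bigoplus_i\cO(t_i-\tau)\to\cO\to\cO_Z\to 0
\]
gives
\[
\ch_2(\cO_Z)=\tau^2-\tfrac12\sum_i(\tau-t_i)^2=t_1t_2+t_1t_3+t_2t_3=3q^2-2q .
\]
By Theorems \ref{th:const} and \ref{th:bundle}, $S/(f_1,f_2,f_3)$ has length $q^2m$ at $\fp$. So it has a graded filtration in which $q^2m$ of the factors are shifts of $S/\fp$ and the others have support of codimension at least three. Since $T$ is finite and free over $S$, we obtain $\ch_2(\cO_Y)=q^2m(3q^2-2q)$. Now \eqref{eq:four} yields
\begin{align*}
c_2(\cE_n)&=\nu^2-\ch_2(\cK_n)=\nu^2-\tfrac12\sum_i d_i^2-\ch_2(\cO_Y)\\
&=q^2m^3-q^2m(3q^2-2q)=q^2m(q-1)^2 .
\end{align*}

A rank two bundle with $c_1=0$ is stable if it has no non-zero section. By Corollary \ref{cor:proj}, it is enough to show that $K_n$ vanishes in degrees at most $\nu$. Let $d$ be the least degree in which $K_n$ is non-zero, and suppose that $d\leq\nu$.

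Let $s,s'\in(K_n)_d$, viewed as vectors with three entries in $S$. Both are orthogonal to $f=(f_1,f_2,f_3)$, whose entries have no common factor. So their cross product is $s\times s'=hf$ for some $h\in S$ of degree $2d-2\nu\leq 0$. If $h$ were a non-zero constant, the Hilbert--Burch theorem would show that $K_n$ is free on $s$ and $s'$. Then $\cE_n$ would be trivial, contrary to $c_2(\cE_n)>0$. Hence $h=0$, and $s$ and $s'$ are linearly dependent over the fraction field of $S$. By the minimality of $d$, the entries of a non-zero element of $(K_n)_d$ have no common factor. It follows that $(K_n)_d$ is spanned by a single vector $s$.

The group $\SL_2$ acts on $S$ through its action on the three columns $(a_i,b_i)$. It preserves the grading and fixes the $\theta_i$, so it acts on $(K_n)_d$. As it has no non-trivial character, it fixes the entries of $s$. The ring of invariants $S^{\SL_2}$ is the polynomial ring $k[\theta_1,\theta_2,\theta_3]=A$ in every characteristic \cite{DP}. Thus $s$ is a syzygy over $A$ of the regular sequence $f_1,f_2,f_3$, and is a combination of Koszul syzygies. This gives $d\geq d_1+d_3=\nu+qm$, a contradiction.
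\end{proof}

\begin{ex}
For $n=1$ we find $c_2=12$, the same as for the Frobenius pull-back of Tango's bundle normalized to have $c_1=0$. For $n=2$ we obtain a stable bundle with $c_2=1008$. It is a twist of the bundle of syzygies of $\theta_1^{16}$, $\theta_2^{16}$ and $\theta_3^7+\theta_1^4\theta_2^4$, where
\[
\theta_1=y_1^4y_5^3+y_2^3y_4^4,\qquad \theta_2=y_2^3y_3^4+y_0^4y_5^3,\qquad \theta_3=y_0^4y_4^4+y_1^4y_3^4 .
\]
\end{ex}

\section{Generators and pull-backs}
\label{se:pullback}

Chern classes vary a great deal under weighted pull-back, so they are not well suited to showing that a bundle is new. We use the number of generators of its module of sections instead.

\begin{defn}
\label{de:related}
A \emph{finite substitution} is a $k$-algebra map $\varphi:T\to T$ which makes $T$ a finite module over itself and for which the $\varphi(y_i)$ have no constant term. Two vector bundles $\cE$ and $\cF$ on $\bP^5$ are \emph{related} if there are finite substitutions $\varphi$ and $\varphi'$ such that
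\[
\Gamma_*(\cE)\otimes_{T,\varphi}T\ \simeq\ \Gamma_*(\cF)\otimes_{T,\varphi'}T
\]
as $T$-modules, without regard to gradings. We write $\mu(\cE)$ for the minimal number of generators of $\Gamma_*(\cE)$.
\end{defn}

\begin{remark}
\label{re:related}
This notion includes the usual ways of making one bundle from another.

(1) A bundle is related to its twists. A finite substitution is flat, so it takes reflexive modules to reflexive modules. A graded reflexive $T$-module is the module of sections of its sheaf. Hence a bundle is related to each of its pull-backs by finite morphisms $\bP^5\to\bP^5$, and to each of its weighted pull-backs. Two bundles with a common pull-back of either kind are related.

(2) Write the cone over the five dimensional quadric as $u_6^2=u_0u_1+u_2u_3+u_4u_5$. In characteristic two it receives the finite map
\[
\rho(y)=(y_0^2,\ldots,y_5^2,\ y_0y_1+y_2y_3+y_4y_5)
\]
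from $\bA^6$, and Tango's bundle is a twist of the pull-back of the Cayley bundle along $\rho$ \cite{Fae}. Let $g=(g_0,\ldots,g_6)$ be any finite map from $\bA^6$ to the cone with $g(0)=0$. Write $g_i(y_0^2,\ldots,y_5^2)=h_i(y)^2$ for $i\leq 5$. The equation of the cone shows that $g(y_0^2,\ldots,y_5^2)=\rho(h_0,\ldots,h_5)$. So every bundle on $\bP^5$ which is a pull-back of the Cayley bundle by a finite map, weighted or not, is related to Tango's.
\end{remark}

\begin{lemma}
\label{le:mu}
If $\cE$ and $\cF$ are related, then $\mu(\cE)=\mu(\cF)$.
\end{lemma}

\begin{proof}
The number $\mu(\cE)$ is the dimension of the fiber of $\Gamma_*(\cE)$ at the origin. This fiber is unchanged by base change along a map which fixes the origin.
\end{proof}

To bound $\mu(\cE_n)$ from below, we study the image of $K_n$ under projection to the second coordinate. This image is the ideal
\[
J=(f_1,f_3):f_2\ \subset\ S.
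\]

\begin{lemma}
\label{le:power}
The ideal $J$ contains $b_2^{qm}$ but not $b_2^{qm-1}$.
\end{lemma}

\begin{proof}
The zero locus of $(f_1,f_3)$ is that of $(\theta_1,\theta_3)$. It consists of the matrices of rank at most one together with the matrices whose second column is zero. So $(f_1,f_3)$ is a complete intersection, and its associated primes are $\fp$ and $\fq=(a_2,b_2)$.

The elements $\theta_1,\theta_3$ form a regular system of parameters of $S_\fp$, so $S_\fp/(f_1,f_3)$ has length $q^2m$. By Theorems \ref{th:const} and \ref{th:bundle}, $S_\fp/(f_1,f_2,f_3)$ has the same length. Hence $f_2$ lies in the $\fp$-primary component of $(f_1,f_3)$. Since $f_2\notin\fq$, the ideal $J$ is the $\fq$-primary component. As $\theta_2\notin\fq$, an element of $S$ belongs to $J$ as soon as it vanishes in the ring $S[1/\theta_2]/(f_1,f_3)$.

In that ring $\theta_1^q$ is a unit multiple of $\theta_3^m$, and therefore $\theta_3^{qm}=0$. Since $m\geq q$, the element
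\[
(b_2\theta_2)^q=b_1^q\theta_1^q+b_3^q\theta_3^q
\]
is a multiple of $\theta_3^q$. Its $m^{th}$ power is zero, and so $b_2^{qm}\in J$.

For the second assertion, set $a_1=b_3=1$ and $a_3=b_1=0$. This sends $\theta_1,\theta_2,\theta_3$ to $a_2,1,b_2$. It therefore maps $J$ into the ideal
\[
(a_2^{q^2},\ a_2^q+b_2^m)=(b_2^{qm},\ a_2^q+b_2^m)
\]
of $k[a_2,b_2]$. The quotient by this ideal is free of rank $q$ over $k[b_2]/(b_2^{qm})$, so $b_2^{qm-1}$ is non-zero in it.
\end{proof}

\begin{thm}
\label{th:gens}
For every $n\geq 1$ we have $\mu(\cE_n)\geq 2^{n+1}$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:proj}, $\mu(\cE_n)$ is the minimal number of generators of the $S$-module $K_n$. This module maps onto $J$. Let $D=k[a_2,b_2]$, and let $\pi:S\to D$ set the other four variables equal to zero. It suffices to show that the ideal $\pi(J)$ of $D$ requires at least $2q$ generators.

We claim that $\pi(J)=J\cap D$. Grade $S$ by the abelian group
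\[
\bZ^3/\bZ\cdot(q-1,\,q-1,\,-2q),
\]
giving $a_i$ and $b_i$ the class of the $i^{th}$ basis vector $\epsilon_i$ as degree. The $f_i$ are homogeneous for this grading, and hence so is $J$. Adding a non-zero multiple of $(q-1,q-1,-2q)$ to $(0,d,0)$ always produces a negative entry. So the component of $S$ of degree $d\epsilon_2$ is the space $D_d$ of binary forms of degree $d$ in $a_2,b_2$. Thus every homogeneous element of $S$ either lies in $D$ or is killed by $\pi$, which proves the claim.

The subspace $J\cap D_d$ is stable under $\SL_2$. If it is non-zero, it contains a non-zero vector fixed by the unipotent group of substitutions $a_2\mapsto a_2+cb_2$, and hence it contains $b_2^d$. By Lemma \ref{le:power}, we conclude that $J\cap D_d=0$ for $d<qm$.

On the other hand, $J\cap D_{qm}$ contains $b_2^{qm}$. It therefore contains
\[
(b_2+ca_2)^{qm}=\sum_{i=0}^m\binom mi c^{qi}\,a_2^{qi}\,b_2^{q(m-i)}
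\]
for all $c\in k$. All of these binomial coefficients are odd, because $m=2^{n+1}-1$. Since $k$ is infinite, $J\cap D_{qm}$ contains each of the $m+1=2q$ monomials in the sum. They lie in the lowest degree of the graded ideal $J\cap D$, so they are part of a minimal set of generators.
\end{proof}

\begin{cor}
\label{cor:new}
Let $k$ have characteristic two.
\begin{enumerate}
\item There is an infinite family of stable rank two bundles on $\bP^5$, no two of which are related.
\item If $\cF$ is any vector bundle on $\bP^5$ and $2^{n+1}>\mu(\cF)$, then $\cE_n$ is not related to $\cF$, nor joined to $\cF$ by a chain of related bundles.
\item For all sufficiently large $n$, no twist of a pull-back of $\cE_n$ by a finite morphism is a pull-back of Tango's bundle or of the Cayley bundle by a finite map, weighted or not.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{th:gens}, the numbers $\mu(\cE_n)$ take infinitely many values. Assertions (1) and (2) follow from this theorem and Lemma \ref{le:mu}. Assertion (3) follows from (2) and Remark \ref{re:related}.
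\end{proof}

\end{document}
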